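\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\m}{\mathfrak m}
\newcommand{\PP}{\mathbb P}
\newcommand{\cJ}{\mathcal J}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\htt}{ht}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\mult}{mult}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{chunk}[theorem]{}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{theorem}

\begin{document}

\title[The Harbourne--Huneke containments]{Degree bounds for multiplier ideals and the Harbourne--Huneke containments}
\author{Claude}
\date{Autonomous unpublished manuscript}
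\subjclass[2020]{13D02, 13D45, 14F18, 14C20}

\begin{abstract}
Harbourne and Huneke conjectured that the ideal $I$ of a fat point scheme in $\PP^N$ satisfies $I^{(Nr)}\subseteq \m^{(N-1)r}I^r$ for all $r$. We prove this for $N=2$ in characteristic zero. For every $N\ge2$, again in characteristic zero, we prove that $I^{(r(m+N-1))}\subseteq \m^r(I^{(m)})^r$, which answers another of their questions. Both results hold for homogeneous radical ideals, with $N$ replaced by the big height.

The method is to read the generator degree of a multiplier ideal from a later twist in its resolution, rather than from its regularity. Using an approximate resolution we also show that a finite set of points in the plane with Seshadri constant $\varepsilon$ has resurgence at most $2-\varepsilon$.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be the homogeneous coordinate ring of $\PP^N$, where $N\ge 2$, let $\m$ be its maximal homogeneous ideal, and let $I$ be the ideal of a finite set of points. Ein, Lazarsfeld, and Smith \cite{ELS} and Hochster and Huneke \cite{HH02} proved that $I^{(r(m+N-1))}\subseteq (I^{(m)})^r$ for all positive $r$ and $m$. Harbourne and Huneke suggested that the left side lies much deeper in the right side. They conjectured that
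\begin{equation}\tag{A}\label{A}
I^{(Nr)}\subseteq \m^{(N-1)r}I^r,
\end{equation}
even for fat points \cite[Conjecture 2.1]{HaHu}, and they asked in \cite[Section 4.2]{HaHu} whether
\begin{align}
I^{(r(m+N-1))}&\subseteq \m^{r}(I^{(m)})^r, \tag{B}\label{B}\\
I^{(r(m+N-1))}&\subseteq \m^{(N-1)r}(I^{(m)})^r. \tag{C}\label{C}
\end{align}
All three statements appear as conjectures in \cite[Section 3]{BCH}. In this paper we prove (\ref{B}) for every $N$, and therefore (\ref{A}) and (\ref{C}) for $N=2$. The field has characteristic zero, and there is no hypothesis on the position of the points, on their multiplicities, or on $r$.

The earlier results that we know of restrict either the points or the exponents. Containment (\ref{A}) holds for star configurations and for general points in $\PP^2$ \cite{HaHu}, and for generic points in $\PP^3$ \cite{Du}. Other special configurations are treated in \cite{BCH}. For general points in $\PP^N$, see \cite{BGHN1,BGHN2} and the recent preprint \cite{Ma}. For arbitrary ideals, Hochster and Huneke \cite{HH07} and Takagi and Yoshida \cite{TY} obtain one factor of $\m$ on the right by adding one to the symbolic exponent on the left. In our graded setting Euler's formula repeats this exchange, at the same price for each factor. The content of (\ref{B}) is that $r$ factors are free. The numerical consequences of (\ref{A}) and (\ref{C}), the inequalities of Chudnovsky and Demailly, have long been known in the plane \cite{EV}. They concern only the initial degrees of the ideals.

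A related point of view appears in Kustin, Polini, and Ulrich \cite{KPU}. They bound the generator degree of a local cohomology module, and hence of a saturation or a symbolic square, without passing through its top degree. They dualize a resolution, possibly an approximate one, and read the bound from a different position than the one which controls the top degree \cite[Theorem 4.3, Corollaries 4.8 and 5.7]{KPU}. Our treatment of multiplier ideals resembles this, and we quote their result on approximate resolutions in \ref{approx}.

Let $u$ be a form in $I^{(Nr)}$ and put $a=\lfloor \deg u/r\rfloor$. As in \cite{ELS}, subadditivity gives a multiplier ideal $K\subseteq I$ with $u\in K^r$. Nadel vanishing shows that $K$ is $a$-regular, which is not enough to produce a factor of $\m$. However, the dual of the resolution of $K$ shows that \emph{every} twist, in every position, is at most $a$. The generators are then read from a later position, and they have degree at most $a-1$ unless $K$ is principal. The principal case is settled by differentiation. One degree saved in each of the $r$ factors is the ideal $\m^r$ in (\ref{B}). Esnault and Viehweg \cite{EV} were the first to use vanishing theorems in this way to bound the degrees of forms through points, and restrictions on the syzygies of multiplier ideals were discovered by Lazarsfeld and Lee \cite{LL}.

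Section~\ref{first} contains the bounds on twists and saturations. The main technical step is Proposition~\ref{key}, and the main result is Theorem~\ref{main}. It applies to radical ideals of any dimension; see Corollary~\ref{bigheight}.

Section~\ref{points} is about points. Corollary~\ref{HH} records (\ref{A}), (\ref{B}), and (\ref{C}). Theorem~\ref{plane} goes further in the plane: if $I$ is the ideal of a finite set of points with Seshadri constant $\varepsilon$, then
$$I^{(n)}\subseteq \m^\ell I^r\quad\text{whenever $\ell\ge 0$ and}\quad 0\le 2r-n\le \varepsilon(r-\ell).$$
The extreme case $\ell=r$ is (\ref{A}). The extreme case $\ell=0$ bounds the resurgence of $I$ by $2-\varepsilon$. For the strict inequality between resurgence and big height, see \cite{GHM,DD} and the recent preprint \cite{BHM}.

We do not prove (\ref{A}) or (\ref{C}) for $N\ge3$, and we prove none of the containments in positive characteristic. Remark~\ref{left} describes the case that remains in higher dimension.

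\section{Conventions and quoted results}

\begin{chunk}\label{notation}
Throughout, $k$ is a field of characteristic zero, $R=k[x_1,\dots,x_d]$ is standard graded with $d\ge3$, and $\m=(x_1,\dots,x_d)$. For a finitely generated graded module $M$, we write $a_i(M)$ for the top degree of $\HH^i_\m(M)$ and $b_j(M)$ for the top degree of $\Tor_j^R(M,k)$. The top degree of the zero module is $-\infty$. Thus $b_j(M)$ is the largest twist in position $j$ of the minimal free resolution of $M$, and $b_0(M)$ is the largest generator degree. By local duality, the initial degree of $\Ext^j_R(M,R)$ is $-a_{d-j}(M)-d$.

If $J$ is a homogeneous ideal, then $J^{\rm sat}$ is its saturation and $J_{\le t}$ is the ideal generated by the forms of $J$ of degree at most $t$. The unit ideal has height $\infty$.
\end{chunk}

\begin{chunk}\label{symbolic}
For a nonzero prime $P$, let $\ord_P$ be the order valuation of the regular local ring $R_P$. If $Q$ is a nonzero proper homogeneous radical ideal, then $Q^{(n)}$ consists of the $f$ with $\ord_Pf\ge n$ for all minimal primes $P$ of $Q$. By the Zariski--Nagata theorem, $f\in Q^{(n)}$ if and only if all partial derivatives of $f$ of order less than $n$ lie in $Q$; see \cite[Section 2.1]{DDGHN}. We use three consequences.
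\begin{enumerate}[\rm(a)]
\item If $f$ is a nonzero form, then $\ord_Pf\le\deg f$.
\item If $f$ is a nonzero form in $Q^{(n+s)}$, then its derivatives of order $s$ lie in $Q^{(n)}$. By Euler's formula, $f$ is a combination of these derivatives with coefficients of degree $s$.
\item Symbolic powers of $Q$ commute with extension of the field $k$.
\end{enumerate}
\end{chunk}

\begin{chunk}\label{multiplier}
Let $k=\mathbb C$. For an effective $\mathbb Q$-divisor $\Delta$ on $\PP^{d-1}$ with multiplier ideal sheaf $\cJ(\Delta)$, define the saturated ideal
$$K(\Delta)=\bigoplus_t\HH^0(\PP^{d-1},\cJ(\Delta)(t))\subseteq R.$$
The following properties are standard.
\begin{enumerate}[\rm(a)]
\item If $f$ is an equation of $\lfloor\Delta\rfloor$, then $K(\Delta)=fK_0$ with $\htt K_0\ge2$. If $\Delta\le\Delta'$, then $K(\Delta')\subseteq K(\Delta)$. See \cite[9.2.31 and 9.2.32]{La}.
\item Let $P\ne\m$ be a homogeneous prime of height $h$. If $\Delta$ has multiplicity at least $n+h-1$ along $V(P)$, then $K(\Delta)\subseteq P^{(n)}$. See \cite[9.3.2 and 9.3.5]{La}.
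\item Nadel's theorem \cite[9.4.8]{La} gives $\HH^i(\cJ(\Delta)(t))=0$ for $i\ge1$ and $t+d>\deg\Delta$. Since $K(\Delta)$ is saturated, this means that
$$a_i(K(\Delta))\le\lfloor\deg\Delta\rfloor-d\quad\text{for all } i.$$
\item If $u$ is a nonzero form and $r$ is a positive integer, then $u\in K(\frac1r\dv u)^r$.
\end{enumerate}
To obtain (d), let $K_{\rm aff}$ be the multiplier ideal of $\frac1r\dv u$ on the affine space $\mathbb A^d$. The subadditivity theorem of \cite{DEL}, see \cite[9.5.20]{La}, gives $u\in K_{\rm aff}^r$. Multiplier ideals commute with pullback along the smooth map $\mathbb A^d\setminus\{0\}\to\PP^{d-1}$ \cite[9.5.45]{La}. Hence $K_{\rm aff}$ agrees with the saturated ideal $K(\frac1r\dv u)$ away from $\m$, and is contained in it.
\end{chunk}

\begin{chunk}\label{approx}
We need the following case of \cite[Proposition 3.6]{KPU}, whose idea is traced there to \cite{GLP}. Let $C_\bullet:\ \cdots\to C_1\to C_0\to0$ be a homogeneous complex of finitely generated graded free $R$-modules, and let $0\le i\le d$. If $\dim\HH_j(C_\bullet)\le j+i$ for all $j\ge1$, then
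$$a_i(\HH_0(C_\bullet))\le b_0(C_{d-i})-d.$$
\end{chunk}

\section{First bounds on twists and saturations}\label{first}

The goal of this section is Proposition~\ref{twists}. It rests on a comparison of neighboring positions in a dualized resolution. The comparison is familiar; the case where the local cohomology vanishes appears at the end of the proof of \cite[Corollary 5.7]{KPU}.

\begin{lemma}\label{neighbor}
If $M$ is a finitely generated graded $R$-module and $j\ge0$, then
$$b_j(M)\le\max\{b_{j+1}(M)-1,\ a_{d-j}(M)+d\}.$$
\end{lemma}

\begin{proof}
Let $F_\bullet$ be the minimal free resolution of $M$ and put $b=b_j(M)$. We may assume that $F_j\ne0$ and $b\ge b_{j+1}(M)$. Choose a basis element $e$ of $F_j^*$ of degree $-b$. Its image lies in $\m F_{j+1}^*$, which is zero in degree $-b$. So $e$ is a cycle of $F_\bullet^*$. It is not a boundary, because the boundaries lie in $\m F_j^*$. Therefore $\Ext^j_R(M,R)$ is nonzero in degree $-b$, and local duality gives $b\le a_{d-j}(M)+d$.
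\end{proof}

\begin{setup}\label{SU1}
Let $J$ be a nonzero homogeneous ideal and $a$ be an integer with $a_i(J)\le a-d$ for all $i$. Write $J=fJ_0$, where $f$ is a greatest common divisor of the elements of $J$, and let $c=\htt J_0$. Thus $c\ge2$.
\end{setup}

\begin{proposition}\label{twists}
In the setup of {\rm\ref{SU1}}, the following statements hold.
\begin{enumerate}[\rm(a)]
\item $b_j(J)\le a$ for all $j\ge 0$.
\item If $J_0\ne R$, then $b_0(J)\le b_{c-1}(J)-c+1\le a-c+1$.
\item Either $b_0(J)\le a-1$, or $J=(f)$ and $\deg f=a$.
\end{enumerate}
\end{proposition}

\begin{proof}
Lemma~\ref{neighbor} gives $b_j(J)\le\max\{b_{j+1}(J)-1,a\}$. Since $b_j(J)=-\infty$ for large $j$, descending induction proves (a).

For (b), note that $\dim R/J_0=d-c$, so $\HH^{d-j}_\m(R/J_0)=0$ for $j<c$. For these $j$ the lemma gives $b_j(R/J_0)\le b_{j+1}(R/J_0)-1$. It follows that $b_1(R/J_0)\le b_c(R/J_0)-c+1$. Now use (a) and the equalities $b_j(J)=b_{j+1}(R/J_0)+\deg f$.

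Assertion (c) follows from (b) if $J_0\neq R$ and from (a) if $J_0=R$.
\end{proof}

In three variables the same twists control the saturations of all powers. The next statement is a form of a theorem in \cite{GGP,Ch}; we derive it from an approximate resolution. It is used only in Theorem~\ref{plane}.

\begin{proposition}\label{saturation}
Adopt the setup of {\rm\ref{SU1}}. Assume that $d=3$ and $b_0(J)\le a-1$. Then for every $r\ge1$ the ideals $J^r$ and $(J^r)^{\rm sat}$ agree in all degrees at least $r(a-1)$.
\end{proposition}

\begin{proof}
Let $F_\bullet$ be the minimal free resolution of $J$ and let $C_\bullet=F_\bullet^{\otimes r}$, so that $\HH_0(C_\bullet)=J^{\otimes r}$. The hypothesis and Proposition~\ref{twists}(a) give $b_0(F_j)\le a-1+j$ for all $j$. Hence $b_0(C_2)\le r(a-1)+2$.

At a prime of height at most one the ideal $J$ is free. Therefore the positive homology of $C_\bullet$ and the kernel of $J^{\otimes r}\to J^r$ have dimension at most one. By \ref{approx} with $i=1$,
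$$a_1(J^{\otimes r})\le b_0(C_2)-3\le r(a-1)-1.$$
The kernel has no second local cohomology, so $\HH^1_\m(J^{\otimes r})$ maps onto $\HH^1_\m(J^r)\cong(J^r)^{\rm sat}/J^r$.
\end{proof}

\section{Generator degrees of multiplier ideals and containments}

We now apply Proposition~\ref{twists} to the multiplier ideal of a single form in a symbolic power.

\begin{setup}\label{SU2}
Let $Q_1,\dots,Q_s$ be nonzero homogeneous radical ideals properly contained in $\m$. Let $h\ge2$ be an integer such that every minimal prime of every $Q_i$ has height at most $h$. Fix positive integers $r,n_1,\dots,n_s$, and put
$$L=\bigcap_iQ_i^{(n_i)}\qquad\text{and}\qquad L'=\bigcap_iQ_i^{(r(n_i+h-1))}.$$
\end{setup}

\begin{proposition}\label{key}
Adopt the setup of {\rm\ref{SU2}} with $k=\mathbb C$. Let $u$ be a nonzero form in $L'$ and let $a=\lfloor\deg u/r\rfloor$. Write $K=K(\frac1r\dv u)=fK_0$ as in {\rm\ref{multiplier}(a)}, and let $c=\min\{h,\htt K_0\}$. Then
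$$K\subseteq L_{\le a-c+1}\qquad\text{and}\qquad u\in\m^{(c-1)r}L^r.$$
\end{proposition}

\begin{proof}
The divisor $\frac1r\dv u$ has multiplicity at least $n_i+h-1$ along every component of $V(Q_i)$. Thus $K\subseteq L$ by \ref{multiplier}(b). By \ref{multiplier}(c), the ideal $K$ and the integer $a$ satisfy the hypothesis of \ref{SU1}.

If $K_0\ne R$, then Proposition~\ref{twists}(b) gives $b_0(K)\le a-c+1$, and the first assertion follows.

Assume that $K_0=R$. Then $K=(f)$ and $c=h$. Since $f$ defines $\lfloor\frac1r\dv u\rfloor$, we can write $u=f^rv$, and the integer $j=a-\deg f$ is non-negative. If $j\ge h-1$, then $f$ itself is an element of $L$ of degree at most $a-h+1$. Suppose that $j<h-1$. We have
$$\deg v<r(a+1)-r(a-j)=r(j+1).$$
If $P$ is a minimal prime of $Q_i$, then \ref{symbolic}(a) yields
$$r\ord_Pf\ge r(n_i+h-1)-\deg v>r(n_i+h-2-j).$$
So $f\in Q_i^{(n_i+h-1-j)}$ for all $i$. By \ref{symbolic}(b), the derivatives of $f$ of order $h-1-j$ lie in $L$ and generate an ideal containing $f$. They have degree $a-h+1$. This completes the proof of the first assertion.

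Finally, \ref{multiplier}(d) gives $u\in K^r\subseteq(L_{\le a-c+1})^r$. The last ideal is generated by forms in $L^r$ of degree at most
$$r(a-c+1)\le\deg u-(c-1)r.$$
In a homogeneous expression for $u$ in terms of these forms, all coefficients lie in $\m^{(c-1)r}$.
\end{proof}

\begin{theorem}\label{main}
In the setup of {\rm\ref{SU2}},
$$\bigcap_iQ_i^{(r(n_i+h-1))}\ \subseteq\ \m^r\Big(\bigcap_iQ_i^{(n_i)}\Big)^r.$$
\end{theorem}

\begin{remark}
The hypothesis $h\ge2$ is needed. If $Q$ is a principal prime, then $Q^{(r)}=Q^r$ is not contained in $\m Q^r$.
\end{remark}

\begin{proof}
The ideals $Q_i$ are defined over a finitely generated subfield of $k$, and this subfield embeds in $\mathbb C$. In characteristic zero, a field extension preserves radical ideals and the heights of their minimal primes. It commutes with symbolic powers by \ref{symbolic}(c), and with products and intersections of ideals. It also preserves and reflects containments. So we may assume that $k=\mathbb C$.

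The ideal $L'$ is homogeneous. Apply Proposition~\ref{key} to each nonzero form in $L'$; the integer $c$ is at least two by \ref{multiplier}(a).
\end{proof}

The next corollary covers radical ideals, for which every $m_i$ is one, and ideals of fat points.

\begin{corollary}\label{bigheight}
Let $P_1,\dots,P_s$ be pairwise incomparable nonzero homogeneous primes, different from $\m$ and of height at most $h$, where $h\ge2$. Let $I=\bigcap_iP_i^{(m_i)}$ with $m_i\ge1$, so that $I^{(n)}=\bigcap_iP_i^{(nm_i)}$. Then for all positive $r$ and $m$,
\begin{enumerate}[\rm(a)]
\item $I^{(r(m+h-1))}\subseteq\m^r(I^{(m)})^r$, and
\item $I^{(r(m+2h-3))}\subseteq\m^{(h-1)r}(I^{(m)})^r$.
\end{enumerate}
In particular, a homogeneous radical ideal $I$ of big height two satisfies $I^{(2r)}\subseteq\m^rI^r$ for all $r$.
\end{corollary}

\begin{proof}
For (a), apply Theorem~\ref{main} with $Q_i=P_i$ and $n_i=mm_i$, and note that $m_i(m+h-1)\ge n_i+h-1$. By \ref{symbolic}(b), the derivatives of order $(h-2)r$ of a form in $I^{(r(m+2h-3))}$ lie in $I^{(r(m+h-1))}$, and
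$$I^{(r(m+2h-3))}\subseteq\m^{(h-2)r}I^{(r(m+h-1))}.$$
So (b) follows from (a).
\end{proof}

\section{Applications to points in projective space}\label{points}

We first record the containments of the introduction.

\begin{corollary}\label{HH}
Let $I$ be the ideal of a fat point scheme in $\PP^N$ over a field of characteristic zero, where $N\ge2$. Then {\rm(\ref{B})} holds for all positive $r$ and $m$. If $N=2$, then {\rm(\ref{A})} and {\rm(\ref{C})} hold as well; that is,
$$I^{(2r)}\subseteq\m^rI^r\qquad\text{and}\qquad I^{(r(m+1))}\subseteq\m^r(I^{(m)})^r.$$
\end{corollary}

\begin{proof}
Apply Corollary~\ref{bigheight}(a) with $h=N$.
\end{proof}

\begin{remark}\label{left}
Let $k=\mathbb C$ and $N\ge3$. Proposition~\ref{key} gives the full power $\m^{(N-1)r}$ in (\ref{A}) and (\ref{C}) for each form $u$ whose ideal $K_0$ defines a finite or empty subset of $\PP^N$. The case left open is that of forms for which $V(K_0)$ has positive dimension.
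\end{remark}

Our second application lowers the symbolic exponent in the plane. Let $Z$ be a nonempty finite subset of $\PP^2_{\mathbb C}$ with ideal $I$. The \emph{Seshadri constant} of $Z$ is
$$\varepsilon=\inf_C\frac{\deg C}{\sum_{p\in Z}\mult_pC},$$
where $C$ runs over the irreducible curves that meet $Z$. A line through a point of $Z$ shows that $\varepsilon\le1$. If the forms of degree $t$ in $I$ have no common factor, then B\'ezout's theorem gives $\varepsilon\ge1/t$. In particular, $\varepsilon\ge1/b_0(I)$.

Let $H$ be the pullback of a line to the blowup of $Z$, and let $E$ be the sum of the exceptional curves. The class $H-\varepsilon E$ is nef, and $H-tE$ is ample for small positive $t$. Hence $\beta H-E$ is ample for every rational $\beta>1/\varepsilon$.

In the next proof the relevant ideal is not a multiplier ideal, and subadditivity only places $u$ in the saturation of its power. The approximate resolution of Proposition~\ref{saturation} removes the saturation.

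\begin{theorem}\label{plane}
Let $I$ be the ideal of a nonempty finite set $Z\subset\PP^2_{\mathbb C}$ with Seshadri constant $\varepsilon$. If $n$, $r$, and $\ell$ are integers with $r\ge1$, $\ell\ge0$, and
$$0\le2r-n\le\varepsilon(r-\ell),$$
then $I^{(n)}\subseteq\m^\ell I^r$.
\end{theorem}

\begin{proof}
Since $0<\varepsilon\le1$, we have $\ell\le r$ and $n\ge r$. Put $\delta=2-n/r$, so that $0\le\delta\le1$. Let $u$ be a nonzero form in $I^{(n)}$, and set
$$\Delta=\tfrac1r\dv u,\qquad K=K(\Delta),\qquad J=K\cap I,\qquad a=\Big\lfloor\frac{\deg u}r+\frac\delta\varepsilon\Big\rfloor.$$
The saturated ideals $J$ and $K$ agree away from $Z$. So the greatest common divisor $f$ of $J$ is an equation of $\lfloor\Delta\rfloor$.

We first show that $J$ and $a$ satisfy the hypothesis of \ref{SU1}. Choose a rational $\beta>1/\varepsilon$ so close to $1/\varepsilon$ that $\lfloor\deg\Delta+\delta\beta\rfloor=a$. Take a large divisible integer $q$ and a general member of the very ample system $|q(\beta H-E)|$. Its image $G\subset\PP^2$ is a reduced irreducible curve of degree $q\beta$. It has multiplicity $q$ at every point of $Z$, and it is not a component of $\Delta$. The divisor
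$$\Delta'=\Delta+\frac\delta qG$$
has multiplicity at least two at every point of $Z$. Moreover $\lfloor\Delta'\rfloor=\lfloor\Delta\rfloor$ and $\lfloor\deg\Delta'\rfloor=a$. By \ref{multiplier}(a) and (b),
$$K(\Delta')\subseteq J\subseteq K\qquad\text{and}\qquad\dim K/K(\Delta')\le1.$$
Thus $\HH^i_\m(K(\Delta'))$ maps onto $\HH^i_\m(J)$ for $i\ge2$. The modules $\HH^0_\m(J)$ and $\HH^1_\m(J)$ vanish because $J$ is saturated. Now \ref{multiplier}(c) gives $a_i(J)\le a-3$ for all $i$.

Next we show that
\begin{equation}\label{insat}
u\in(J^r)^{\rm sat}.
\end{equation}
Let $P$ be the ideal of a point of $\PP^2$. If the point is not in $Z$, or if $K\subseteq P$, then $J_P=K_P$, and $u\in J_P^r$ by \ref{multiplier}(d). Otherwise $J_P=PR_P$, and $u\in J_P^r$ because $n\ge r$. This proves (\ref{insat}).

Proposition~\ref{twists}(c) leaves two cases. Suppose that $b_0(J)\le a-1$. The definition of $a$ and the hypothesis give
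$$\deg u-r(a-1)\ \ge\ r-\frac{2r-n}\varepsilon\ \ge\ \ell\ \ge\ 0.$$
By (\ref{insat}) and Proposition~\ref{saturation}, $u$ lies in $J^r$. This ideal is generated in degrees at most $r(a-1)$, so $u\in\m^\ell J^r\subseteq\m^\ell I^r$.

Suppose instead that $J=(f)$ and $\deg f=a$. Write $u=f^rv$. Since $a>\deg u/r+\delta/\varepsilon-1$, we obtain
$$\deg v<r-\frac{r\delta}\varepsilon\le r-r\delta=n-r.$$
For the ideal $P$ of any point of $Z$, it follows that $r\ord_Pf\ge n-\deg v>r$. Hence $f\in I^{(2)}$, and $I^{(2)}\subseteq\m I$ by \ref{symbolic}(b). We conclude that $u\in\m^rI^r\subseteq\m^\ell I^r$.
\end{proof}

The \emph{resurgence} $\rho(I)$ of Bocci and Harbourne \cite{BH} is the supremum of the ratios $n/r$ with $I^{(n)}\not\subseteq I^r$. The containment $I^{(2r-1)}\subseteq I^r$ can fail for $r=2$ \cite{DST}. The next corollary gives an explicit range in which it holds.

\begin{corollary}\label{resurgence}
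In the situation of Theorem~{\rm\ref{plane}}, $I^{(n)}\subseteq I^r$ whenever $n/r\ge2-\varepsilon$. In particular,
$$\rho(I)\le2-\varepsilon\le2-\frac1{b_0(I)}.$$
Furthermore, $I^{(2r-1)}\subseteq\m^{r-b_0(I)}I^r$ for all $r\ge b_0(I)$.
\end{corollary}

\begin{proof}
For the first assertion we may assume that $n\le2r$, and we take $\ell=0$ in the theorem. For the last, take $n=2r-1$ and $\ell=r-b_0(I)$, and use $\varepsilon\ge1/b_0(I)$.
\end{proof}

\begin{example}
Let $Z$ be the set of pairwise intersections of $t\ge3$ lines, no three of which are concurrent, and let $g$ be the product of their equations. The ideal $I$ is generated by forms of degree $t-1$. The form $g^r$ lies in $I^{(2r)}$ and has degree $tr$, whereas $\m^{r+1}I^r$ starts in degree $tr+1$. So the exponent of $\m$ in Corollary~\ref{HH} is optimal in the plane for every $r$.

Each line contains $t-1$ points of $Z$, so $\varepsilon=1/(t-1)$. Comparing degrees shows that $g^s\notin I^r$ when $(t-1)r>ts$. Thus $\rho(I)\ge2-2/t>2-2\varepsilon$, and the saving in Corollary~\ref{resurgence} is correct up to a factor of two for these configurations. For a single point, $\varepsilon=\rho(I)=1$ and the bound is attained.
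\end{example}

\begin{thebibliography}{99}

\bibitem{BGHN1} S.~Bisui, E.~Grifo, H.~T.~H\`a, and T.~T.~Nguyen, {\em Chudnovsky's conjecture and the stable Harbourne--Huneke containment}, Trans. Amer. Math. Soc. Ser. B {\bf 9} (2022), 371--394.

\bibitem{BGHN2} S.~Bisui, E.~Grifo, H.~T.~H\`a, and T.~T.~Nguyen, {\em Demailly's conjecture and the containment problem}, J. Pure Appl. Algebra {\bf 226} (2022), 106863.

\bibitem{BHM} S.~Bisui, H.~T.~H\`a, and D.~Mahato, {\em Stable Harbourne conjecture and expected resurgence}, arXiv:2612.03012.

\bibitem{BCH} C.~Bocci, S.~Cooper, and B.~Harbourne, {\em Containment results for ideals of various configurations of points in $\PP^N$}, J. Pure Appl. Algebra {\bf 218} (2014), 65--75.

\bibitem{BH} C.~Bocci and B.~Harbourne, {\em Comparing powers and symbolic powers of ideals}, J. Algebraic Geom. {\bf 19} (2010), 399--417.

\bibitem{Ch} K.~Chandler, {\em Regularity of the powers of an ideal}, Comm. Algebra {\bf 25} (1997), 3773--3776.

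\bibitem{DDGHN} H.~Dao, A.~De Stefani, E.~Grifo, C.~Huneke, and L.~N\'u\~nez-Betancourt, {\em Symbolic powers of ideals}, in: Singularities and foliations. Geometry, topology and applications, Springer, 2018, 387--432.

\bibitem{DEL} J.-P.~Demailly, L.~Ein, and R.~Lazarsfeld, {\em A subadditivity property of multiplier ideals}, Michigan Math. J. {\bf 48} (2000), 137--156.

\bibitem{DD} M.~DiPasquale and B.~Drabkin, {\em On resurgence via asymptotic resurgence}, J. Algebra {\bf 587} (2021), 64--84.

\bibitem{Du} M.~Dumnicki, {\em Containments of symbolic powers of ideals of generic points in $\PP^3$}, Proc. Amer. Math. Soc. {\bf 143} (2015), 513--530.

\bibitem{DST} M.~Dumnicki, T.~Szemberg, and H.~Tutaj-Gasi\'nska, {\em Counterexamples to the $I^{(3)}\subset I^2$ containment}, J. Algebra {\bf 393} (2013), 24--29.

\bibitem{ELS} L.~Ein, R.~Lazarsfeld, and K.~E.~Smith, {\em Uniform bounds and symbolic powers on smooth varieties}, Invent. Math. {\bf 144} (2001), 241--252.

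\bibitem{EV} H.~Esnault and E.~Viehweg, {\em Sur une minoration du degr\'e d'hypersurfaces s'annulant en certains points}, Math. Ann. {\bf 263} (1983), 75--86.

\bibitem{GGP} A.~V.~Geramita, A.~Gimigliano, and Y.~Pitteloud, {\em Graded Betti numbers of some embedded rational $n$-folds}, Math. Ann. {\bf 301} (1995), 363--380.

\bibitem{GHM} E.~Grifo, C.~Huneke, and V.~Mukundan, {\em Expected resurgences and symbolic powers of ideals}, J. London Math. Soc. {\bf 102} (2020), 453--469.

\bibitem{GLP} L.~Gruson, R.~Lazarsfeld, and C.~Peskine, {\em On a theorem of Castelnuovo, and the equations defining space curves}, Invent. Math. {\bf 72} (1983), 491--506.

\bibitem{HaHu} B.~Harbourne and C.~Huneke, {\em Are symbolic powers highly evolved?}, J. Ramanujan Math. Soc. {\bf 28A} (2013), 247--266.

\bibitem{HH02} M.~Hochster and C.~Huneke, {\em Comparison of symbolic and ordinary powers of ideals}, Invent. Math. {\bf 147} (2002), 349--369.

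\bibitem{HH07} M.~Hochster and C.~Huneke, {\em Fine behavior of symbolic powers of ideals}, Illinois J. Math. {\bf 51} (2007), 171--183.

\bibitem{KPU} A.~R.~Kustin, C.~Polini, and B.~Ulrich, {\em Degree bounds for local cohomology}, arXiv preprint, 2015.

\bibitem{La} R.~Lazarsfeld, {\em Positivity in algebraic geometry II}, Springer, Berlin, 2004.

\bibitem{LL} R.~Lazarsfeld and K.~Lee, {\em Local syzygies of multiplier ideals}, Invent. Math. {\bf 167} (2007), 409--418.

\bibitem{Ma} Malara, {\em From Demailly's inequality to Harbourne--Huneke containments for general points}, arXiv:2610.08335.

\bibitem{TY} S.~Takagi and K.~Yoshida, {\em Generalized test ideals and symbolic powers}, Michigan Math. J. {\bf 57} (2008), 711--724.

\end{thebibliography}
\end{document}
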